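# Freud's Conjecture and the Strong Szegő Theorem in Several Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a convex potential $V$ on $\mathbb R^N$ we attach a circular convex set $Z\subset\mathbb C^N$ and a family of ellipses in $\mathbb R^N$ indexed by $\partial Z$. We prove that the recurrence matrices of the orthonormal polynomials for $e^{-nV}dx$ commute asymptotically, and that their joint distribution converges, along all degrees, to a limit given by the equilibrium measure of $Z$. We deduce a strong Szegő theorem and a central limit theorem with explicit variance. No smoothness, symmetry or strict convexity is assumed. The results cover all convex Freud weights and Lebesgue measure on every convex body.

## Introduction

Let $\mu$ be an absolutely continuous measure on $\mathbb R^N$ with finite moments. Let $\mathcal P_k$ be the polynomials of degree at most $k$. Put $H_k=\mathcal P_k\ominus\mathcal P_{k-1}$ in $L^2(\mu)$ and $h_k=\dim H_k$, and let $\Pi_k$ be the projection onto $H_k$. Multiplication by $x_i$ splits as
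$$X_i=A_i+B_i+A_i^*,\qquad A_i:H_k\to H_{k+1},\quad B_i=B_i^*:H_k\to H_k .$$
This is the three-term recurrence (see [DX]). The blocks of $A_i$ are quotients of consecutive matrices of leading coefficients.

For $N=1$ the blocks are numbers. Their convergence is Rakhmanov's theorem [R] on an interval. For the weight $e^{-|x|^\gamma}$ it is, after scaling, Freud's conjecture, proved by Lubinsky, Mhaskar and Saff [LMS]. The corresponding fluctuation results are the strong Szegő theorem and Johansson's central limit theorem [J]. Breuer and Duits [BD] derived such theorems from the limits of the recurrence coefficients.

For $N>1$, Bloom [Bl] related weighted polynomials to circular sets and found the $d$-th root asymptotics of the leading coefficients for homogeneous exponential weights. He pointed out that much finer results are known in one variable. The later general results [BBW], [F] are also of first order: they describe $\mathcal P_d$ as a whole, whose dimension is of order $d^N$. Recurrence matrices and fluctuations depend on the single layer $H_d$, whose dimension is of order $d^{N-1}$.

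To our knowledge, limits at this order were known only in the presence of special structure, such as product measures [BH] or Zoll operators [GO]. Deleporte and Lambert [DL] treat the related case of free fermions in $\mathbb R^N$ and obtain a central limit theorem without identifying the variance. Berman [Be] treats smooth weights on complex manifolds.

In this paper we find these limits for all log-concave weights. Our standing assumptions are the following.

- $V:\mathbb R^N\to(-\infty,+\infty]$ is convex and lower semicontinuous, is finite on some open set, and tends to $+\infty$ at infinity.
- $d\mu=e^{-nV-g_n}dx$, where $g_n$ is Lipschitz and $\epsilon_n:=\operatorname{Lip}(g_n)/n\to0$.
- $n,d\to\infty$ and $d/n\to1$.

For $a\in\mathbb C^N$ and $b\in\mathbb R^N$ consider the ellipse $x_{a,b}(\theta)=b+ae^{i\theta}+\bar ae^{-i\theta}$, and set
$$I(a,b)=\frac1{2\pi}\int_0^{2\pi}V(x_{a,b}(\theta))\,d\theta,\qquad F(a)=\min_bI(a,b),\qquad \|z\|=\inf_{s>0}\frac{e^{F(sz)/2}}{s}.$$
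Then $\|\cdot\|$ is a complex norm. Its unit ball $Z$ has the equilibrium measure $\mu_{eq}(Z)=(dd^c\log^+\|z\|)^N$, of mass $(2\pi)^N$.

For $z\in\partial Z$ the infimum is attained at a unique $s(z)$. An *extremal ellipse* over $z$ is a pair $(a,b)$ with $a=s(z)z$ and $I(a,b)=F(a)$. We will see that it is unique for $\mu_{eq}(Z)$-almost every $z$. Let $\sigma$ be the image of $(2\pi)^{-N}\mu_{eq}(Z)$ under $z\mapsto(a,b)$.

The main results are:

**Theorem 4.1.** *For every noncommutative polynomial $w$,*
$$\lim\frac1{h_d}\operatorname{tr}\big(\Pi_d\,w(A,A^*,B)\,\Pi_d\big)=\int w(a,\bar a,b)\,d\sigma(a,b).$$
*In particular $\|[S,T]\Pi_d\|_{HS}^2=o(h_d)$ for any two of the operators $A_i,A_i^*,B_i$.*

Let $K$ be the projection onto $\mathcal P_d$. Let $S_f=\sum_jf(x_j)$, where the $x_j$ are the points of the determinantal process with kernel $K$. Write $\hat f_m(a,b)$ for the Fourier coefficients of $f\circ x_{a,b}$, and put
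$$\mathcal V(f)=\int\sum_{m\ge1}m\,|\hat f_m(a,b)|^2\,d\sigma(a,b).$$

**Theorem 5.1.** *Let $f$ be a real $C^1$ function with bounded gradient. Then $\operatorname{Var}S_f/h_d\to\mathcal V(f)$, and*
$$\log\det\big(Ke^fK|_{\mathcal P_d}\big)=\operatorname{tr}(KfK)+\tfrac12\mathcal V(f)\,h_d+o(h_d).$$
*Moreover $(S_f-\mathbb ES_f)/\sqrt{h_d}$ converges in law to a centered Gaussian of variance $\mathcal V(f)$.*

Convexity cannot simply be dropped: for two intervals the recurrence coefficients in general do not converge.

Section 1 derives two operator inequalities from convexity. Section 2 characterizes $\mu_{eq}(Z)$ by holomorphic moments. Sections 3 and 4 show that these facts force every limit of the recurrence matrices to be commutative. Section 5 contains the Szegő theorem and examples.

Several ingredients have earlier sources. Extremal ellipses of convex bodies come from [Lu], [Ba], [BLM], and for $N=1$ the functional $I$ appears in [KRV]. Section 2 combines Minty's parametrization [Mi] with a Gaussian localization in the manner of [BT]. The limits in section 3 are an analogue of the right limits of [LS].

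## 1. Preliminaries

We translate so that $V$ is finite near $0$. Convexity gives $V\ge c|x|-C$ with $c>0$. We write $a\cdot y=\sum a_jy_j$ and $d^c=i(\bar\partial-\partial)$. A *complex disc* of radius $|v|>0$ is a set $\{p+\zeta v:|\zeta|\le1\}$.

The functions $I$ and $F$ are convex, lower semicontinuous and finite near $0$, and they grow at least linearly. Also $F(e^{i\phi}a)=F(a)$. Put $F^*(y)=\sup_a(2\operatorname{Re}y\cdot a-F(a))$ and
$$\mathcal W=\{(a,b,y):I(a,b)+F^*(y)\le2\},$$
$$\Gamma=\{(a,y):F(a)+F^*(y)\le2,\ a\cdot y=1\},$$
$$C_y=\{(a,b):I(a,b)+F^*(y)=2\operatorname{Re}y\cdot a\}.$$
The sets $\mathcal W$ and $\Gamma$ are compact, and $\mathcal W$ is convex. The convex set $C_y$ consists of the minimizers of $I(a,b)-2\operatorname{Re}y\cdot a$. On $\Gamma$ we have $F(a)+F^*(y)=2$. Let $\|y\|_*=\max_{\|z\|\le1}|y\cdot z|$.

**Lemma 1.1.**

(i) *$\|\cdot\|$ is a complex norm, and $s(z)$ exists and is unique for $z\ne0$.*

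(ii) *If $(a,y)\in\Gamma$, then $s(a)=1$, $\|a\|=e^{F(a)/2}$ and $\|y\|_*=1/\|a\|$.*

(iii) *$y\cdot a$ is real on $C_y$. If $(a,b\pm e)\in C_y$, then $(a+\zeta e,b)\in C_y$ for $|\zeta|\le1/2$.*

**Proof:** (i) The function $te^{F(z/t)/2}$ is jointly convex in $z$ and $t>0$, so its infimum over $t$ is convex. Homogeneity and positivity are clear. The function $F(sz)/2-\log s$ is strictly convex in $s$ and tends to $+\infty$ at both ends.

(ii) We have $F(sz)\ge F(a)+2s\operatorname{Re}y\cdot z-2$. Since $e^{t-1}\ge t$, it follows that $s^{-1}e^{F(sz)/2}\ge e^{F(a)/2}\operatorname{Re}y\cdot z$. Equality holds for $z=a$, $s=1$.

(iii) The first assertion follows from the rotation invariance of $F$. For the second, $V(x+te)+V(x-te)$ increases with $|t|$. Hence
$$I(a+\zeta e,b)+I(a-\zeta e,b)\le I(a,b+e)+I(a,b-e).$$
So both points on the left minimize $I-2\operatorname{Re}y\cdot a$. ∎

Let $\mathsf N$ be the operator equal to $k$ on $H_k$. An operator has *degree* $m$ if it maps each $H_k$ into $H_{k+m}$. Let $D_i$ be the component of degree $-1$ of $n^{-1}\partial_i$.

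Identify $H_k$ with the homogeneous polynomials of degree $k$ by taking top-degree parts. Then $A_i$ becomes multiplication by $x_i$, and $D_i$ becomes $n^{-1}\partial_i$. Therefore
$$[A_i,A_j]=[D_i,D_j]=0,\qquad[D_i,A_j]=\delta_{ij}/n,\qquad \sum_iA_iD_i=\mathsf N/n.\tag{1.1}$$
Define the block matrix $Y_i$ by $\langle Y_ip,q\rangle=n^{-1}\int\partial_i(p\bar q)\,d\mu$. Its components of degrees $-1,0,1$ are $D_i,0,D_i^*$.

For operators $U,W$ with polynomial kernels put $\langle U,W\rangle=\operatorname{tr}W^*U$ and
$$\mathcal E(U,W)=\frac1n\sum_i\iint(\partial_{x_i}-\partial_{x_i'})\big[(x_i-x_i')U\overline W\big]\,d\mu(x)\,d\mu(x')=\sum_i\big\langle[X_i,U],[Y_i,W]\big\rangle .$$
This form is Hermitian, and $\mathcal E(X_iU,W)=\mathcal E(U,X_iW)$. Put
$$LU=\sum_i[D_i,[A_i,U]]=\sum_i[A_i,[D_i,U]],\qquad L^\dagger U=(L(U^*))^* .$$
Then $L^\dagger$ is the adjoint of $L$. If $U$ and $W$ have the same degree, comparing degrees gives
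$$\mathcal E(U,W)=\langle(L+L^\dagger)U,W\rangle.\tag{1.2}$$

**Lemma 1.2.** *For a polynomial $p$, a point $x'$ with $V(x')<\infty$, and a polynomial kernel $U$,*
$$\int\big(V(x)-V(x')-\epsilon_n|x-x'|\big)|p|^2d\mu\le\frac1n\int\operatorname{div}\big((x-x')|p|^2\big)d\mu,\tag{1.3}$$
$$\mathcal E(U,U)\ge-2\epsilon_n\iint|x-x'|\,|U|^2d\mu\,d\mu.\tag{1.4}$$

**Proof:** Suppose $V$ is $C^1$ with Lipschitz gradient. Integrate by parts, and use
$$(x-x')\cdot\nabla V(x)\ge V(x)-V(x'),\qquad (x-x')\cdot(\nabla V(x)-\nabla V(x'))\ge0.$$
In general apply this to $V_j(x)=\min_t(V(t)+j|x-t|^2)$. These functions increase to $V$ and have a common lower bound $c|x|-C'$. Pass to the limit by dominated convergence, using Fatou's lemma for the term containing $V_j(x)$. ∎

**Lemma 1.3.** *The blocks of $A_i,B_i,D_i$ within $\mathcal P_{2d}$ are bounded in norm, uniformly for large $n$. Fix $a'\in\mathbb C^N$. Uniformly over unit vectors $p\in\mathcal P_{2d}$, and with $\langle T\rangle=\langle Tp,p\rangle$,*
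$$I(\langle A\rangle,\langle B\rangle)+2\operatorname{Re}a'\cdot\langle D\rangle\le F(a')+2\langle\mathsf N\rangle/n+o(1).\tag{1.5}$$

**Proof:** Assume $I(a',b')=F(a')<\infty$. Apply (1.3) to $p_\theta=e^{-i\theta\mathsf N}p$ and $x'=x_{a',b'}(\theta)$, and average over $\theta$. The right side becomes
$$(2\langle\mathsf N\rangle+N)/n-2\operatorname{Re}a'\cdot\langle D\rangle .$$

The same computation with $x'=0$ shows that the average of $\int|x||p_\theta|^2d\mu$ is bounded. For $p\in H_k$ this bounds the blocks of $A$ and $B$, by the Cauchy–Schwarz inequality. It also shows that the term containing $\epsilon_n$ is $o(1)$.

Jensen's inequality gives $\int V|p_\theta|^2d\mu\ge V(x_{\langle A\rangle,\langle B\rangle}(\theta))$, and (1.5) follows. Taking finitely many small $a'$ in (1.5) bounds $\langle D\rangle$, and hence the blocks of $D$. ∎

## 2. The equilibrium measure of a circular convex set

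Let $\Phi(a)=\|a\|^2$ and
$$\operatorname{gap}(a,y)=\|a\|^2+\|y\|_*^2-2\operatorname{Re}a\cdot y\ge0.$$
The cone $\Lambda=\{\operatorname{gap}=0\}$ is the graph of the subdifferential of $\Phi$. Let $\Lambda_1$ be its part over $\partial Z$. By Lemma 1.1(ii),
$$\nu(a,y)=(a/\|a\|,\ \|a\|y)$$
is a Lipschitz map from $\Gamma$ to $\Lambda_1$.

For $p=(a,y)$ and $p'=(a',y')$ put $G(p,p')=(a-a')\cdot(y-y')$. The subgradient inequalities for $\Phi$ and its conjugate $\|\cdot\|_*^2$ give
$$\operatorname{gap}(p')\ge-2\operatorname{Re}G(p,p')\qquad(p\in\Lambda,\ p'\in\mathbb C^{2N}).\tag{2.1}$$

For each $u\in\mathbb C^N$ there is exactly one $p(u)=(a,y)\in\Lambda$ with $a+\bar y=u$. Its first component minimizes $\Phi(a)+|a-u|^2$. By (2.1) the map $p(u)$ is Lipschitz, with a constant independent of the norm. Taking $p=p(a'+\bar y')$ in (2.1) gives
$$\operatorname{dist}(p',\Lambda)^2\le\operatorname{gap}(p').\tag{2.2}$$

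Let $\Omega=i\sum da_j\wedge dy_j$, and write the pullback of $\Omega^N$ under $p$ as $J(u)\,du$. Call $p(u)$ *good* if $p$ is differentiable at $u$ and $J(u)\ne0$. The form $\Omega^N$ is a constant multiple of the holomorphic volume form. So at a good point the real-linear map $dp$ extends to a complex-linear isomorphism of $\mathbb C^{2N}$. In particular the tangent plane to $\Lambda$ there contains no complex line.

**Theorem 2.1.** *There is exactly one positive measure $\lambda$ on $\Lambda_1$ such that*
$$\int a^\alpha y^\beta d\lambda=\int_{|u|=1}u^\alpha\bar u^\beta\,du\quad\text{for all }\alpha,\beta,\tag{2.3}$$
*where $du$ is normalized surface measure. Its $a$-marginal is $(2\pi)^{-N}\mu_{eq}(Z)$, and $\lambda$-almost every point is good.*

**Proof:** For a measure $\lambda$ on $\Lambda_1$, let $\hat\lambda$ be the image of $2Nr^{2N-1}dr\otimes\lambda$, $0\le r\le1$, under $(r,p)\mapsto rp$. We regard $\hat\lambda$ as a measure in the variable $u$.

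*Existence.* Suppose first that $\Phi$ is smooth off $0$ and strongly convex. On $\Lambda$ we then have $y=\partial\Phi/\partial a$, $a\cdot y=\Phi$ and $\Omega=\frac12dd^c\Phi$. In particular $J\ge0$.

The form $a^\alpha y^\beta e^{-a\cdot y}\Omega^N$ is closed on $\mathbb C^{2N}$. Apply Stokes' theorem to the graphs associated with $(1-t)\Phi+t|a|^2$. It shows that the integral of this form over $\Lambda$ is the same as for the Euclidean norm. By homogeneity, the same holds for the integral of $a^\alpha y^\beta\Omega^N$ over $\Lambda\cap\{\Phi\le1\}$.

So, for a constant $c_N$, the measure $c_NJ\,du$ on $\{\Phi\le1\}$ has the form $\hat\lambda_0$, where $\lambda_0$ satisfies (2.3). With $\rho=\log\|\cdot\|$, the $a$-marginal of $\lambda_0$ is proportional to $d^c\rho\wedge(dd^c\rho)^{N-1}$ on $\partial Z$. This is $\mu_{eq}(Z)$.

A general norm is a limit of norms of this kind. The maps $p(u)$ then converge locally uniformly with bounded Lipschitz constants, so their Jacobian minors converge weak\*. The equilibrium measures converge by the continuity of the Monge–Ampère operator under uniform limits [K]. Thus $J\ge0$ in general, and $\hat\lambda_0=c_NJ\,du$ on $\{\Phi\le1\}$ defines a measure $\lambda_0$ with all the stated properties.

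*Uniqueness.* Let $\lambda$ satisfy (2.3). Then $\kappa=\hat\lambda-\hat\lambda_0$ annihilates all entire functions of $p$. Let $\kappa'$ be the density of its absolutely continuous part. Take a good point $p_0=p(u_0)$ such that
$$|\kappa-\kappa'(u_0)du|\big(B(u_0,r)\big)=o(r^{2N}).$$
This last condition holds for Lebesgue-almost every $u_0$. Choose a complex quadratic form $q$ with $q(dp(u_0)v)=|v|^2$ for all $v$.

We have $\operatorname{Re}G(p,p_0)\ge0$ on $\Lambda$. Suppose equality holds at $p=p(u)$. Then the function $\operatorname{gap}$ is convex on the segment $[p_0,p]$, so this segment lies in $\Lambda$. It follows that $p-p_0=dp(u_0)(u-u_0)$, and so $q(p-p_0)=|u-u_0|^2$.

Near $u_0$ we have $\operatorname{Re}q(p(u)-p_0)\ge\frac12|u-u_0|^2$. By compactness, for large $C$ the polynomial $\psi(p)=q(p-p_0)+CG(p,p_0)$ satisfies $\operatorname{Re}\psi\ge c|u-u_0|^2$ on the support of $\kappa$, with $c>0$. Hence
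$$0=\lim_{M\to\infty}M^N\int e^{-M\psi}d\kappa=\kappa'(u_0)\int e^{-\psi_2(v)}dv .$$
Here $\psi_2$ is a complex-valued quadratic form on $\mathbb R^{2N}$ with positive definite real part, so the last integral is nonzero.

Thus $\kappa'=0$ almost everywhere on $\{J\ne0\}$, which gives $\hat\lambda\ge\hat\lambda_0$. Both measures have mass one, so they are equal. ∎

Let $\Sigma_m$ be the set of $p\in\Lambda_1$ with the following property: for each $s\in(0,1]$, $\Lambda$ contains a complex disc of radius $s/m$ centered within $ms$ of $p$. This set is compact and invariant under the rotations $(a,y)\mapsto(e^{i\phi}a,e^{-i\phi}y)$.

**Lemma 2.2.**

(i) *$\lambda(\Sigma_m)=0$. If a convex set $C\subset\Gamma$ contains a complex disc, then $\nu(C)\subset\Sigma_m$ for some $m$.*

(ii) *Let $(a,y)\in\Gamma$ with $\nu(a,y)$ good. There is no sequence $r\to0$ along which $(a_r,b_r\pm e_r)\in C_y$, $|e_r|\asymp r$ and $a_r-a=O(r^2)$. In particular $I(a,\cdot)$ has a unique minimizer.*

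**Proof:** Suppose there are complex discs of radius $\asymp r\to0$, lying within $O(r)$ of a point of $\Lambda$, on which $\operatorname{gap}=o(r^2)$. Then that point is not good. Otherwise (2.2) and rescaling by $1/r$ would give a complex disc in the tangent plane.

(i) The preceding observation gives $\lambda(\Sigma_m)=0$.

The convex functions $F$ and $F^*$ have constant sum on $C$, so both are affine there. Consider a complex disc in $C$ with center $(a_0,y_0)$. On it the affine function $F(a)-2\operatorname{Re}y_0\cdot a$ is minimal at the center, and hence constant. By Lemma 1.1(iii), $y_0\cdot a$ is real on the disc, so it too is constant. Thus $F$ is constant on the disc, and $\nu$ maps the disc linearly onto one of comparable radius. Now apply this to the discs $(1-s)p+s\Delta$, where $p\in C$ and $\Delta$ is the given disc.

(ii) By Lemma 1.1(iii), $(a',b_r)\in C_y$ for $a'=a_r+\zeta e_r$, $|\zeta|\le1/2$. The number $t=y\cdot a'$ is real, so it is constant on this disc, and $t=1+O(r^2)$. We have $\|a'\|\le e^{F(a')/2}=\|a\|e^{t-1}$. Therefore
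$$\operatorname{gap}(a'/\|a\|,\|a\|y)\le e^{2(t-1)}+1-2t=O(r^4).$$
This contradicts the goodness of $\nu(a,y)$. ∎

## 3. The limit algebra

Let $\mathcal A$ be the free unital $*$-algebra on symbols $A_i$, $D_i$, $B_i=B_i^*$, of degrees $1,-1,0$. Let $\mathcal A_0$ be the $*$-subalgebra generated by the $A_i$ and $D_i$. By Lemma 1.3, every subsequence of $(n,d)$ has a further subsequence along which
$$\tau_k(U)=\lim h_d^{-1}\operatorname{tr}(\Pi_{d+k}U\Pi_{d+k})$$
exists for all $U\in\mathcal A$ and $k\in\mathbb Z$. We fix such a subsequence.

Each $\tau_k$ is a state and vanishes on words of nonzero degree. If $W$ has degree $m$, then $\tau_k(UW)=\tau_{k+m}(WU)$. The generators are bounded in the GNS representations, uniformly in $k$.

Write $U\equiv0$ if $\tau_k(U^*U)=0$ for all $k$. Such elements form a two-sided $*$-ideal. By (1.1), the $A_i$ and $D_j$ all commute modulo this ideal, and $A\cdot D\equiv1$. Hence $L$ commutes, modulo the ideal, with left and right multiplication by $A_i$ and $D_i$. Also
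$$LU\equiv2U-T_+U-T_-U,\qquad T_+U=\sum A_iUD_i,\quad T_-U=\sum D_iUA_i.\tag{3.1}$$

Computing the trace in the monomial basis gives
$$\tau_k(A^\alpha D^\beta)=\int_{|u|=1}u^\alpha\bar u^\beta du.\tag{3.2}$$
Indeed, both sides vanish for $\alpha\ne\beta$. For $\alpha=\beta$, both equal the mean of $t^\alpha$ over the simplex $t_j\ge0$, $\sum t_j=1$.

Let $\bar\tau$ be any pointwise limit of the averages $(2M+1)^{-1}\sum_{|k|\le M}\tau_k$ along a sequence $M\to\infty$. It is a trace. Consider the $C^*$-algebra generated in the GNS representation of $\bar\tau$ or of some $\tau_k$. Every state $\varphi$ of this algebra satisfies
$$(\varphi(A),\varphi(B),\varphi(D))\in\mathcal W.\tag{3.3}$$
For the vector states defined by elements of $\mathcal A$, this follows from (1.5) and the convexity and lower semicontinuity of $I$. All states lie in the closed convex hull of these.

For a finitely supported $\chi:\mathbb Z\to\mathbb R$ write $U\chi$ for $U\chi(\mathsf N-d)$. If $U$ is homogeneous, (1.2), (1.4) and (3.1) give
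$$Q_U(\chi):=\lim\frac{\mathcal E(U\chi,U\chi)}{h_d}=2\operatorname{Re}\sum_k\chi_k\,\tau_k\Big(U^*\big(2\chi_kU-\chi_{k-1}T_+U-\chi_{k+1}T_-U\big)\Big)\ge0.\tag{3.4}$$

**Proposition 3.1.** *The image of $\mathcal A_0$ in the GNS representation of $\bar\tau$ is commutative.*

**Proof:** Let $\mathfrak A$ be the $C^*$-algebra generated by this image. The trace $\bar\tau$ is faithful on it.

*Step 1: $L=0$ on $\mathfrak A$.* In (3.4) take $\chi$ to be the indicator of $[-M,M]$ and divide by $2M+1$. In the limit we get $\operatorname{Re}\bar\tau(U^*LU)\ge0$, first for homogeneous $U$ and then for all $U$.

So $L+L^\dagger\ge0$ on $L^2(\bar\tau)$. Consequently $LU=0$ implies $L^\dagger U=0$, that is, $L(U^*)=0$. The kernel of $L$ thus contains $1$ and is closed under adjoints and under multiplication by $A_i$ and $D_i$ on either side. It therefore contains $\mathfrak A$.

*Step 2: extreme traces.* We use two standard facts.

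- A tracial state of a separable unital $C^*$-algebra is the barycenter of a probability measure on the extreme tracial states, and each of these generates a factor [Di, §6.8].
- For a factor $\mathcal M$, the product map from the algebraic tensor product $\mathcal M\otimes\mathcal M'$ is injective [KR, §5.5].

Let $\tau$ be an extreme trace of $\mathfrak A$, with GNS representation $\pi$. Apply the second fact to left and right multiplications on $L^2(\tau)$. Step 1 and (3.1) give
$$\sum_i\big(\pi(A_i)\otimes\pi(D_i)+\pi(D_i)\otimes\pi(A_i)\big)=2\,(1\otimes1).$$
Hence $\varphi(A)\cdot\varphi(D)=1$ for every state $\varphi$ of $\pi(\mathfrak A)$. By (3.3), the compact convex set $C_\tau$ of all the values $(\varphi(A),\varphi(D))$ lies in $\Gamma$.

Suppose $C_\tau$ contains no complex disc. Then a complex-affine change of coordinates puts it inside $\mathbb R^{2N}$. The corresponding combinations of the $\pi(A_i)$ and $\pi(D_i)$ are self-adjoint and commute. So the factor is $\mathbb C$, and $\tau$ is a character. Otherwise Lemma 2.2(i) gives $\nu(C_\tau)\subset\Sigma_m$ for some $m$.

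*Step 3: almost every extreme trace is a character.* For a tracial state, $|\tau(T)|$ is at most the spectral radius of $T$. Indeed, if that radius is less than $1$, conjugation by $(\sum_kT^{*k}T^k)^{1/2}$ turns $T$ into a contraction.

Call a polynomial $P(a,y)$ *balanced* if each of its monomials has the same degree in $a$ as in $y$. Then $P\circ\nu=P$. Characters of the Banach algebra generated by the $\pi(A_i)$ and $\pi(D_i)$ extend to states. Therefore
$$|\tau(P(A,D))|\le\max_{\nu(C_\tau)}|P|\qquad\text{for balanced }P.$$

Let $\mathcal T_m$ be the closed set of traces satisfying $|\tau(P(A,D))|\le\max_{\Sigma_m}|P|$ for all balanced $P$. Split the barycentric integral for $\bar\tau$ into its parts over $\mathcal T_m$ and over the complement. By the Hahn–Banach theorem, these parts are represented on balanced polynomials by positive measures on $\Sigma_m$ and on $\Lambda_1$ respectively.

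Average the two measures over rotations. By (3.2) their sum then satisfies (2.3), so it equals $\lambda$. Since $\lambda(\Sigma_m)=0$, the set $\mathcal T_m$ has measure zero. By Step 2, almost every $\tau$ is a character. As $\bar\tau$ is faithful, $\mathfrak A$ is commutative. ∎

We now remove the average over $k$.

**Proposition 3.2.** *The state $\tau_k$ does not depend on $k$, and is therefore a trace on $\mathcal A$. Modulo $\equiv$, the algebra $\mathcal A_0$ is commutative and $L+L^\dagger$ vanishes on $\mathcal A$.*

**Proof:** Let $1_k$ be the indicator of $\{k\}$. For $U,W\in\mathcal A$, the number $\mathcal E(U\chi,W1_k)$ does not depend on $\chi$, provided $\chi=1$ on a large enough interval about $k$. This holds because $[X_i,U]$ is a band matrix. Call $U$ *flat* if this number is $o(h_d)$ for all $W$ and $k$.

The flat elements form a vector space. This space is closed under left multiplication by $X_i=A_i+B_i+A_i^*$, since $\mathcal E(X_iU,W)=\mathcal E(U,X_iW)$.

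Fix $\phi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and put $\chi^M_k=\phi(k/M)$. We claim that for homogeneous $U$,
$$Q_U(\chi^M)\to0\iff U\text{ is flat}\iff(L+L^\dagger)U\equiv0.\tag{3.5}$$

By (1.4), the form $\mathcal E(U,W)+2\epsilon_n\iint|x-x'|U\overline W$ is positive semidefinite. For the operators in question its second term is $o(h_d)$. So the Cauchy–Schwarz inequality shows that the first condition implies the second. The second implies the third by (1.2).

Under the third condition, $Q_U$ is given by a bounded real symmetric tridiagonal matrix with zero row sums. Hence $Q_U(\chi^M)\le C\sum_k(\chi^M_{k+1}-\chi^M_k)^2\to0$. This proves (3.5).

*The algebra $\mathcal A_0$.* Suppose $U\in\mathcal A_0$ is homogeneous and $LU\equiv0$. Put $R=\sum_i[A_i,U]D_i$. Then $T_\pm U\equiv U\pm R$, and the inner bracket in (3.4) becomes
$$(2\chi_k-\chi_{k-1}-\chi_{k+1})U+(\chi_{k+1}-\chi_{k-1})R .$$
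It follows that
$$Q_U(\chi^M)\le \frac CM+\frac CM\sum_{|k|\le CM}\tau_k(R^*R)^{1/2}.$$
The right side tends to $0$, because Proposition 3.1 gives $\bar\tau(R^*R)=0$ for every choice of $\bar\tau$. By (3.5), $L^\dagger U\equiv0$, that is, $L(U^*)\equiv0$. The argument of Step 1 above now shows that $LU\equiv0$ for all $U\in\mathcal A_0$.

On the other hand, for every $U\in\mathcal A$,
$$\tau_k(LU)=\tau_k(L^\dagger U)=2\tau_k(U)-\tau_{k-1}(U)-\tau_{k+1}(U).\tag{3.6}$$
A bounded sequence on $\mathbb Z$ with vanishing second differences is constant. So $\tau_k=\bar\tau$ on $\mathcal A_0$, and $\mathcal A_0$ is commutative modulo $\equiv$.

*The algebra $\mathcal A$.* The operator $L+L^\dagger$ now commutes with left multiplication by $A_i,A_i^*,D_i,D_i^*$. By (3.5), multiplying a flat word on the left by any of these gives a flat word. The same is then true of $B_i=X_i-A_i-A_i^*$.

Since $1$ is flat, all words are flat. Hence $L+L^\dagger\equiv0$ on $\mathcal A$, and (3.6) shows that $\tau_k$ is independent of $k$. ∎

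## 4. Asymptotics of the recurrence matrices

Write $\tau$ for the common value of the $\tau_k$. Let $\mathfrak B$ be the $C^*$-algebra generated by $\mathcal A$ in its GNS representation. There $(A,D)$ is a commuting normal tuple. Let $E$ be its spectral measure, which by (3.3) is supported in $\Gamma$.

By (3.2) and Theorem 2.1, the image of $\tau\circ E$ under $\nu$ is $\lambda$. In particular $\nu(p)$ is good for $\tau\circ E$-almost every $p$.

**Proposition 4.1.** *$\mathfrak B$ is commutative.*

**Proof:** Fix $p=(a,y)\in\Gamma$ with $\nu(p)$ good. Let $b(p)$ be the unique minimizer of $I(a,\cdot)$.

Consider any representation of $\mathfrak B$ containing a unit vector $\xi$ with $A\xi=a\xi$ and $D\xi=y\xi$. We claim that $B\xi=b(p)\xi$.

Put $S=2-\operatorname{Re}(y\cdot A+a\cdot D)$, where $\operatorname{Re}$ denotes the self-adjoint part. By normality, $\xi$ is also an eigenvector of $A^*$ and $D^*$. So $S\xi=0$, and
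$$2SB_j\xi=\big((L+L^\dagger)B_j\big)\xi=0 .$$

Let $(a',b',y')$ be the expectation of $(A,B,D)$ in a unit vector of $\ker S$. Then $\operatorname{Re}(y\cdot a'+a\cdot y')=2$. By (3.3),
$$2\ge I(a',b')+F^*(y')\ge\big(2\operatorname{Re}y\cdot a'-F^*(y)\big)+\big(2\operatorname{Re}a\cdot y'-F(a)\big)=2 .$$
Thus $(a',b')\in C_y$.

Let $\eta\in\ker S$ be a unit vector orthogonal to $\xi$, and put $\beta=\langle B\xi,\eta\rangle\in\mathbb C^N$. We apply the last conclusion to the vectors $(\xi\pm re^{i\phi}\eta)/\sqrt{1+r^2}$. Since $\langle A\xi,\eta\rangle=\langle A\eta,\xi\rangle=0$, we obtain
$$(a_r,b_r\pm e_r)\in C_y,\qquad a_r=a+O(r^2),\qquad e_r=\frac{2r\operatorname{Re}(e^{-i\phi}\beta)}{1+r^2}.$$
By Lemma 2.2(ii), $\operatorname{Re}(e^{-i\phi}\beta)=0$ for every $\phi$. So $\beta=0$.

As $B_j\xi\in\ker S$, it follows that $B\xi=b\xi$ for some $b\in\mathbb R^N$. Then $(a,b)\in C_y$, which forces $b=b(p)$. The claim is proved.

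It follows that $\|(B_j-b_j(p))E(O)\|\to0$ as the neighborhood $O$ shrinks to $p$. Otherwise a weak\* limit of vector states would give, in its GNS representation, a vector $\xi$ contradicting the claim.

Given $\epsilon>0$, we can therefore cover almost all of $\Gamma$ by countably many disjoint Borel sets $O_l$, with associated points $p_l$, such that $\|(B_j-b_j(p_l))E(O_l)\|\le\epsilon$. Since $\tau$ is a trace, $B_j$ is within $\epsilon$ of $\sum_lb_j(p_l)E(O_l)$ in $L^2(\tau)$. Hence $B_j$ lies in the commutative von Neumann algebra generated by $(A,D)$. ∎

**Theorem 4.1.** *The extremal ellipse over $z$ is unique for $\mu_{eq}(Z)$-almost every $z$. For every noncommutative polynomial $w$,*
$$\lim h_d^{-1}\operatorname{tr}\big(\Pi_d\,w(A,A^*,B)\,\Pi_d\big)=\int w(a,\bar a,b)\,d\sigma .$$

**Proof:** By Proposition 4.1, $\tau$ is integration against a probability measure on the joint spectrum of $(A,B,D)$. By (3.3) this spectrum lies in $\mathcal W\cap\{a\cdot y=1\}$. On that set $(a,y)\in\Gamma$ and $I(a,b)=F(a)$. So, by Lemma 1.1(ii), $(a,b)$ is an extremal ellipse over $z=a/\|a\|$.

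The point $\nu(a,y)$ has law $\lambda$. By Theorem 2.1, $z$ has law $(2\pi)^{-N}\mu_{eq}(Z)$. By Lemma 2.2(ii), the extremal ellipse over $z$ is almost surely unique. Thus $(a,b)$ has law $\sigma$.

This limit does not depend on the subsequence chosen in section 3, and the theorem follows. ∎

Taking $w$ to be a polynomial in $X_1,\dots,X_N$ gives the limiting density of a single layer. All moments converge and the limit has compact support, so the method of moments applies.

**Corollary 4.1.** *Let $\{p_\alpha\}_{|\alpha|=d}$ be an orthonormal basis of $H_d$. Then $h_d^{-1}\sum_{|\alpha|=d}|p_\alpha|^2d\mu$ converges weakly to the image of $\sigma\otimes d\theta/2\pi$ under $(a,b,\theta)\mapsto x_{a,b}(\theta)$.*

## 5. The strong Szegő theorem

The determinantal process with kernel $K$ satisfies $\mathbb Ee^{S_f}=\det(Ke^fK|_{\mathcal P_d})$ and $\mathbb ES_f=\operatorname{tr}KfK$. Its variance is
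$$\operatorname{Var}S_f=\|(1-K)fK\|_{HS}^2=\frac12\iint|f(x)-f(x')|^2K(x,x')^2\,d\mu\,d\mu.\tag{5.1}$$

**Theorem 5.1.** *Let $f$ be a real $C^1$ function with bounded gradient. Then:*

(i) $\operatorname{Var}S_f/h_d\to\mathcal V(f)$;

(ii) $\log\det(Ke^fK|_{\mathcal P_d})=\operatorname{tr}(KfK)+\frac12\mathcal V(f)h_d+o(h_d)$;

(iii) *$(S_f-\mathbb ES_f)/\sqrt{h_d}$ converges in law to a centered Gaussian of variance $\mathcal V(f)$.*

**Proof:** (i) Let $q$ be a real polynomial, and let $q_m$ be the component of degree $m$ of $q(X)$. Then
$$\operatorname{Var}S_q=\sum_{m\ge1}\ \sum_{k=d-m+1}^d\|q_m\Pi_k\|_{HS}^2 .$$
Theorem 4.1 applies to each of the levels $k$, and gives $\operatorname{Var}S_q/h_d\to\mathcal V(q)$.

To pass to $f$, let $d\omega_n=h_d^{-1}|x-x'|^2K(x,x')^2d\mu\,d\mu$. We have $[X_i,K]=A_i\Pi_d-\Pi_dA_i^*$. So Lemma 1.3 gives a constant $C$ such that
$$\limsup\int(|x|+|x'|)^{2l}d\omega_n\le C^{2l+2}\qquad\text{for every }l\ge0.$$
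Fix $R>C$ so large that the ball of radius $R$ contains all the ellipses in the support of $\sigma$. Letting $l\to\infty$ shows that, for any function of polynomial growth, its $\omega_n$-integral over $\{|x|+|x'|>R\}$ tends to $0$.

Choose $q$ with $|\nabla(f-q)|\le\epsilon$ on this ball. By (5.1), $\limsup\operatorname{Var}S_{f-q}/h_d\le C^2\epsilon^2$. Also $\mathcal V(f-q)\le C'\epsilon^2$, by Parseval's formula on each ellipse. Since $\sqrt{\operatorname{Var}}$ and $\sqrt{\mathcal V}$ are seminorms, (i) follows.

(ii), (iii) Let $\operatorname{Var}_t$ denote the variance for the measure $e^{tf}\mu$. It is the second derivative of $\log\mathbb Ee^{tS_f}$ with respect to $t$. Hence
$$\log\mathbb Ee^{t(S_f-\mathbb ES_f)}=t^2\int_0^1(1-s)\operatorname{Var}_{st}S_f\,ds .$$
For every bounded sequence $t_n$, the functions $g_n-t_nf$ satisfy our standing assumptions, with the same $V$. So (i) holds for $\operatorname{Var}_t$, uniformly for bounded $t$.

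Taking $t=1$ gives (ii). Taking $t=v/\sqrt{h_d}$ shows that the moment generating functions converge to $e^{v^2\mathcal V(f)/2}$, which gives (iii). ∎

Theorem 5.1 remains true if a fixed bounded, uniformly continuous function is added to $g_n$. Such a function is a uniform limit of Lipschitz functions. Moreover $\operatorname{Var}S_f$ is the squared Hilbert–Schmidt norm of the map $p\mapsto fp$ from $\mathcal P_d$ to $L^2(\mu)/\mathcal P_d$. So changing the density by a factor between $e^{-\epsilon}$ and $e^\epsilon$ changes the variance by a factor between $e^{-2\epsilon}$ and $e^{2\epsilon}$.

**Example 5.1 (Freud weights).** Let $H$ be convex, positively homogeneous of degree $\gamma\ge1$, and positive off the origin. Consider the fixed measure $e^{-H}dx$. As in [Bl, Example 4.1], the substitution $x=d^{1/\gamma}x'$ reduces it to the case $V=H$, $n=d$.

So Theorem 4.1 holds for the matrices $d^{-1/\gamma}A_i$ and $d^{-1/\gamma}B_i$ of $e^{-H}dx$, with
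$$Z=\{F\le2/(\gamma e)\},\qquad s(z)=e^{1/\gamma}\ \text{ on }\partial Z.$$
This is the analogue of Freud's conjecture in $\mathbb R^N$. For $N=1$ and $H=|x|^\gamma$, the equation $F(a)=2/\gamma$ gives Freud's constant
$$|a|=\frac12\left(\frac{\sqrt\pi\,\Gamma(\gamma/2)}{\Gamma((\gamma+1)/2)}\right)^{1/\gamma}.$$

**Example 5.2 (Convex bodies).** Let $V$ be $0$ on a convex body and $+\infty$ outside it, and take $n=d$. Then $\mu$ may be Lebesgue measure on the body times any positive Lipschitz function. For Theorem 5.1 any positive continuous function is allowed.

Here $Z$ is the set of $a$ for which some translate of the ellipse $x_{a,0}$ lies in the body, and $s(z)=1$ on $\partial Z$.

For the cube $[-1,1]^N$, the set $Z$ is the polydisc of radius $1/2$. The measure $\sigma$ is Haar measure on its distinguished boundary, with $b=0$.

For the unit disc, $Z=\{|a_1+ia_2|+|a_1-ia_2|\le1\}$. A $\sigma$-random ellipse is centered at the origin and has major semi-axis $1$. Its direction is uniformly distributed, and its minor semi-axis is uniform on $[0,1]$.

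## References

[Ba] M. Baran, Plurisubharmonic extremal functions and complex foliations for the complement of convex sets in $\mathbb R^n$, Michigan Math. J. 39 (1992).

[BBW] R. Berman, S. Boucksom and D. Witt Nyström, Fekete points and convergence towards equilibrium measures on complex manifolds, Acta Math. 207 (2011).

[BD] J. Breuer and M. Duits, Central limit theorems for biorthogonal ensembles and asymptotics of recurrence coefficients, J. Amer. Math. Soc. 30 (2017).

[Be] R. Berman, Determinantal point processes and fermions on complex manifolds: bulk universality, arXiv:0811.3341.

[BH] R. Bardenet and A. Hardy, Monte Carlo with determinantal point processes, Ann. Appl. Probab. 30 (2020).

[Bl] T. Bloom, Weighted polynomials and weighted pluripotential theory, Trans. Amer. Math. Soc. 361 (2009).

[BLM] D. Burns, N. Levenberg and S. Ma'u, Pluripotential theory for convex bodies in $\mathbb R^N$, Math. Z. 250 (2005).

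[BT] M. S. Baouendi and F. Trèves, A property of the functions and distributions annihilated by a locally integrable system of complex vector fields, Ann. of Math. 113 (1981).

[Di] J. Dixmier, *$C^*$-algebras*, North-Holland, 1977.

[DL] A. Deleporte and G. Lambert, Universality for free fermions and the local Weyl law for semiclassical Schrödinger operators, arXiv:2109.02121.

[DX] C. Dunkl and Y. Xu, *Orthogonal Polynomials of Several Variables*, 2nd ed., Cambridge University Press, 2014.

[F] S. Finski, Bernstein–Markov measures and Toeplitz theory, arXiv:2506.01610.

[GO] V. Guillemin and K. Okikiolu, Spectral asymptotics of Toeplitz operators on Zoll manifolds, J. Funct. Anal. 146 (1997).

[J] K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998).

[K] M. Klimek, *Pluripotential Theory*, Oxford University Press, 1991.

[KR] R. Kadison and J. Ringrose, *Fundamentals of the Theory of Operator Algebras I*, Academic Press, 1983.

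[KRV] M. Krishnapur, B. Rider and B. Virág, Universality of the stochastic Airy operator, Comm. Pure Appl. Math. 69 (2016).

[LMS] D. Lubinsky, H. Mhaskar and E. Saff, A proof of Freud's conjecture for exponential weights, Constr. Approx. 4 (1988).

[LS] Y. Last and B. Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators, Invent. Math. 135 (1999).

[Lu] M. Lundin, The extremal PSH for the complement of convex, symmetric subsets of $\mathbb R^N$, Michigan Math. J. 32 (1985).

[Mi] G. Minty, Monotone (nonlinear) operators in Hilbert space, Duke Math. J. 29 (1962).

[R] E. A. Rakhmanov, On the asymptotics of the ratio of orthogonal polynomials I, II, Mat. Sb. 103 (1977) and 118 (1982).
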